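# Bounded-Degree Universal Graphs for Planar Graphs, Minor-Free Graphs and Well-Shaped Meshes

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper presents universal graphs that are optimal in both size and degree. We show that for every $\Delta$ there is a constant $D$ such that, for every $N$, a single graph with $N$ vertices and maximum degree at most $D$ contains every $N$-vertex planar graph of maximum degree $\Delta$ as a spanning subgraph. The same holds for bounded-degree graphs excluding any fixed minor, and for the dual graphs of well-shaped meshes in any fixed dimension. Such a host was constructed for trees in 1989. For planar graphs, earlier work obtained a linear number of edges. Our construction adapts a technique from external memory path traversal, in which a graph is partitioned by separators and the neighbourhoods of the boundaries are covered a second time. As applications, we obtain induced-universal graphs of linear size and bounded degree, and an $O(N)$-bit representation in which each step along a path probes $O(1)$ bits.

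## 1 Introduction

Following an edge in a stored graph usually means reading a pointer of about $\lg N$ bits. Regular structures avoid this cost. In a grid or a heap, the position of a neighbour is one of a few values determined by the current position. It is natural to ask whether irregular graphs, such as road networks and finite-element meshes, can be arranged in the same way.

This is a question about universal graphs. A graph $H$, the *host*, is *universal* for a family if every member of the family is isomorphic to a subgraph of $H$. If $H$ has bounded degree, then a constant number of bits identifies each step of a path in any member. Such a host is also a single network of processors that simulates every network in the family without slowdown.

Our starting point is the representation of bounded-degree planar graphs in Dillabaugh's thesis [13], which builds on the blocking of Agarwal et al. [2]. There, the graph is partitioned recursively by separators, and vertices receive short labels local to their regions. A neighbourhood of each boundary vertex is stored again, so that a path reaching a boundary continues in an overlapping component. Boundary vertices are rare enough to be given longer labels at negligible cost.

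In [13], stored tables translate between the labels of different components. A fixed host has no such tables. We therefore spread each translation over the whole boundary neighbourhood, changing a constant number of symbols per step.

### 1.1 Previous Work

Bhatt, Chung, Leighton and Rosenberg [7] constructed a host with $N$ vertices and bounded degree for the $N$-vertex trees of bounded degree. For bounded-degree planar graphs their host has $O(N\lg N)$ edges. For bounded-degree graphs with separators of size $N^\alpha$, where $\alpha>1/2$, it has $O(N^{2\alpha})$ edges. Capalbo [9] reduced the planar bound to $O(N)$ edges; see also Capalbo and Kosaraju [10]. These results bound the number of edges. To our knowledge, it has remained open whether the theorem for trees extends to planar graphs, even if the bounded-degree host is allowed $O(N)$ vertices.

Both restrictions on the family matter. A host for all trees needs $\Omega(N\lg N)$ edges [12], and a host for all graphs of maximum degree three needs $\Omega(N^{4/3})$ edges [3]. Without a degree bound, hosts with $N^{1+o(1)}$ vertices and edges are known for planar graphs [17] and, recently, for every proper minor-closed class [15]. These hosts contain the graphs as induced subgraphs. For bounded-degree planar graphs, Chung [11] gave an induced-universal graph with $O(N\lg N)$ vertices; see also [1].

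We use several ideas from other sources.

- The passage from sphere packings to hyperbolic space appears in Benjamini, Schramm and Timár [6].
- The embedding of hyperbolic space in a product of binary trees is due to Buyalo, Dranishnikov and Schroeder [8].
- The shifted cuts in Lemma 8 are standard in the study of asymptotic dimension.
- The decomposition in Section 4.3 is modelled on the tree-partitions of Ding and Oporowski [14].
- Lemma 15 is a version of the tree layout of [7].
- Expanders are used to remove spare host vertices in [17], and Lemma 19 resembles Montgomery's robust matchings [23].

### 1.2 Our Results

1. In Section 4, we show that the vertices of a bounded-degree $K_t$-minor-free graph can be given distinct addresses, each consisting of a constant number of stacks, so that crossing an edge takes a constant number of pushes and pops. The same holds for well-shaped meshes.
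2. In Section 5, we show that every bounded-degree class with such addresses and with separators of size $O(N^\alpha)$, $\alpha<1$, has a host with exactly $N$ vertices and bounded degree. The main step is to superimpose the names of several overlapping regions on one short tape.
3. In Section 6, we deduce the result for planar graphs, minor-free graphs and meshes, and give the two applications.

Sections 2 and 3 contain the definitions and the blocking on which these results rely.

## 2 Preliminaries

Graphs are finite and simple, and $\lg$ denotes $\log_2$. We write $\Gamma[Y]$ for the set $Y$ together with its neighbours. Constants may depend on the class of graphs and on the degree bound $\Delta$, but not on $N$ or on the individual graph.

**Separators and packings.** A class is *separable* if there are constants $\kappa$ and $\alpha,\beta\in(0,1)$ with the following property. The vertices of every $m$-vertex subgraph of a member can be split into a set of size at most $\kappa m^\alpha$ and two sets of size at most $\beta m$, with no edge between the latter two.

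A *$\theta$-packing* of $G$ in $\mathbb R^d$ assigns to each vertex $v$ a ball with centre $z_v$ and radius $r_v>0$. The balls have disjoint interiors, and $|z_u-z_v|\le\theta\min(r_u,r_v)$ for every edge $uv$. A graph with such a packing is a subgraph of a $\theta$-overlap graph in the sense of [22], and so are all of its subgraphs.

**Lemma 1 ([4], [22]).** *For fixed $t$, the $K_t$-minor-free graphs are separable. For fixed $\theta$ and $d\ge2$, the graphs with a $\theta$-packing in $\mathbb R^d$ are separable.*

A simplicial mesh is *well-shaped*, with aspect ratio $\rho$, if each simplex lies in a ball of radius at most $\rho$ times its inradius. Its *dual graph* joins the simplices that share a facet.

**Lemma 2.** *(a) A connected planar graph of maximum degree $\Delta$ has a $\theta$-packing in $\mathbb R^2$, where $\theta$ depends only on $\Delta$. (b) The dual graph of a well-shaped mesh in $\mathbb R^d$, $d\ge2$, has a $2\rho(1+\rho)$-packing.*

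*Proof.* (a) Graphs with at most two vertices are trivial. Any other is a subgraph of a triangulation of maximum degree $O(\Delta)$ [20]. Insert a new triangle in one face, triangulate the ring around it, and make the new triangle the outer face. By Koebe's theorem [21], the result is the contact graph of a disc packing. Every original disc is surrounded by $O(\Delta)$ others, so the ring lemma [25] bounds the ratio of the radii of two adjacent original discs.

(b) Use the inscribed balls. Let two adjacent simplices have inradii $r$ and $r'$. An edge of their common facet has length at least $2r$ and at most $2\rho r'$. Hence $r\le\rho r'$, and likewise $r'\le\rho r$. The centres are at distance at most $2\rho(r+r')$. ∎

**Words.** The words over a finite alphabet form a tree, in which the parent of a word is obtained by deleting its last letter. We write $\operatorname{dist}$ for distance in this tree, and $u|_s$ for the prefix of $u$ of length $\min(s,|u|)$. Then
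$$\operatorname{dist}(u|_s,u'|_{s'})\le \operatorname{dist}(u,u')+|s-s'|. \tag{1}$$

Hyperbolic space $\mathbb H^{d+1}$ is quasi-isometric to a hyperbolic group with a $d$-sphere as its boundary. The main theorem of [8] therefore gives the following.

**Lemma 3 ([8]).** *For every $d$ there are a constant $b$ and maps $F_1,\dots,F_{d+1}$ from $\mathbb H^{d+1}$ to binary words such that any two points $x,y$ at hyperbolic distance $s$ satisfy*
$$s/b-b\le\sum_i\operatorname{dist}(F_i(x),F_i(y))\le bs+b.$$

**Surfaces and minors.**

**Lemma 4 ([16]).** *Let $G$ be a connected graph of Euler genus $g$, and fix a root. There is a set $Z$ with at most $2g$ vertices at each distance from the root such that $G-Z$ is planar.*

A graph is *$a$-almost-embeddable* if deleting at most $a$ vertices leaves a union $G_0\cup G_1\cup\dots\cup G_s$, $s\le a$, of the following form.

- $G_0$ is embedded in a surface of Euler genus at most $a$, and $G_1,\dots,G_s$ are pairwise vertex-disjoint.
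- Each $G_i$, $i\ge1$, has its own disc in the surface. The interiors of the discs avoid $G_0$ and one another. The common vertices $x_1,\dots,x_p$ of $G_0$ and $G_i$ lie in this order on the boundary of the disc.
- $G_i$ has a path-decomposition $(W_1,\dots,W_p)$ with $x_j\in W_j$ and $|W_j|\le a$.

In a tree-decomposition, the *adhesion set* of a tree edge is the intersection of its two bags. The *torso* at a node is the subgraph induced by its bag, with the adhesion set of each incident tree edge made into a clique.

**Lemma 5 ([24]).** *For every $t$ there is an $a$ such that every $K_t$-minor-free graph has a tree-decomposition with adhesion sets of size at most $a$ and with $a$-almost-embeddable torsos.*

**The local lemma.** We use the following form of the Lovász local lemma.

**Lemma 6 ([5]).** *Consider finitely many events, each determined by a subset of some independent random variables. Suppose that, for each event, the probabilities of that event and of all events sharing a variable with it sum to at most $1/4$. Then with positive probability no event occurs.*

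**Address systems.** An *address system of complexity $c\ge2$* for $G$ consists of maps $f_1,\dots,f_c$ from $V(G)$ to words over $\{1,\dots,c\}$ such that:

1. distinct vertices have distinct *addresses* $(f_1(v),\dots,f_c(v))$; and
2. $\operatorname{dist}(f_i(u),f_i(v))\le c$ for every edge $uv$ and every $i$.

We can always increase $c$ by adding maps whose value is the empty word.

**Lemma 7.**

*(a) If condition 2 holds and each address is shared by at most $c$ vertices, then $G$ has an address system of complexity $c+1$.*

*(b) Let a map from $V(G)$ to $V(G')$ send adjacent vertices to vertices at distance at most $b$, and take each value at most $b$ times. If $G'$ has an address system of complexity $c$, then $G$ has one of complexity $bc+1$.*

*(c) If every component of $G$ has an address system of complexity $c$, then so does $G$.*

*(d) At the cost of increasing $c$ by one, we may assume that all words of one chosen vertex are empty.*

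*Proof.* For (a), add a one-letter word that distinguishes the vertices sharing an address. For (b), compose the maps and apply (a). For (c), give the components distinct words of equal length and use these as prefixes of $f_1$. For (d), re-root each tree of words at the word of the chosen vertex. Every node then has at most $c+1$ children. ∎

## 3 Blocking Strategy

In this section we cover a graph by overlapping regions at every scale. We then describe how a label belonging to a region is erased gradually as a path approaches the boundary of that region. Let $G$ have an address system of complexity $c$, and put $q=2^c$.

**Lemma 8.** *For every integer $k\ge1$ there are partitions $\mathcal P_{k,1},\dots,\mathcal P_{k,q}$ of $V(G)$ into* regions, *and* local words *$w_{k,j,1}(v),\dots,w_{k,j,c}(v)$ over $\{1,\dots,c\}$, of length less than $4ck$, with the following properties.*

*(a) Distinct vertices in one region of $\mathcal P_{k,j}$ have distinct tuples of local words. In particular, a region has at most $(c+1)^{4c^2k}$ vertices.*

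*(b) For adjacent vertices in one region, corresponding local words are at distance at most $c$.*

*(c) For every $v$ there is a $j$ such that all vertices within distance $k$ of $v$ lie in one region of $\mathcal P_{k,j}$.*

*Proof.* Let $m=ck$, and prefix every word of every address with $4m$ copies of the letter $1$. For a shift $s\in\{0,2m\}$, split a word into a *stem*, whose length is congruent to $s$ modulo $4m$, and a *tail* of length less than $4m$.

There are $q$ ways to choose a shift for each of $f_1,\dots,f_c$. Each choice defines a partition, in which two vertices share a region when all of their stems agree. The local words are the tails. This gives (a) and (b).

For any word, one of the two shifts gives a tail with length in $[m,3m)$. Under that shift, all words within distance $m$ have the same stem. Choose such a shift for each $f_i(v)$. A path with at most $k$ edges changes each word by at most $m$, which proves (c). ∎

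Let $\delta_{k,j}(v)$ be the largest integer $r\le k$ such that all vertices within distance $r$ of $v$ lie in the same region of $\mathcal P_{k,j}$ as $v$.

Using every scale at once would change too many symbols per step, so each vertex will use only three. Fix integers $A,\lambda\ge1$ and a *height* function $h:V(G)\to\mathbb Z_{\ge0}$ that changes by at most $\lambda$ along each edge. A *scale* is a power of two, $k\ge1$. It is *active* at height $h$ if $Ak/2<h<4Ak$. At most three scales are active at any height, and they are consecutive. Define the *exposure*
$$e_{k,j}(v)=\max\bigl\{0,\ \min\{\delta_{k,j}(v),\ 2h(v)-Ak,\ 4Ak-h(v)\}\bigr\}.$$

**Lemma 9.**

*(a) We have $0\le e_{k,j}(v)\le k$, and $e_{k,j}(v)=0$ unless $k$ is active at height $h(v)$.*

*(b) Exposure changes by at most $2\lambda$ along an edge. It is zero at both ends if they lie in different regions of $\mathcal P_{k,j}$.*

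*(c) If $h(v)\ge A$, there is a pair $(k,j)$ with $Ak\le h(v)<2Ak$ and $e_{k,j}(v)=k$.*

*(d) Let $w(v)$ be a word that changes by at most $c$ along edges inside regions of $\mathcal P_{k,j}$, and let $b$ be a positive integer. Then $w(v)|_{b\,e_{k,j}(v)}$ changes by at most $c+2\lambda b$ along every edge.*

*Proof.* Part (a) is immediate. The function $\delta_{k,j}$ changes by at most one along an edge inside a region, and vanishes at both ends of any other edge. This gives (b). For (c), take the scale with $Ak\le h(v)<2Ak$ and apply Lemma 8(c). Part (d) follows from (b) and (1). ∎

For each $v$ with $h(v)\ge A$, we fix one pair as in (c) and call it the *home* of $v$.

## 4 Address Systems for Meshes and Minor-Free Graphs

We begin with packings, and then extend the planar case to surfaces and to excluded minors.

### 4.1 Packings

**Lemma 10.** *For fixed $\theta$ and $d$, the graphs with a $\theta$-packing in $\mathbb R^d$ have address systems of bounded complexity. So do the planar graphs of maximum degree at most $\Delta$.*

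*Proof.* Send $v$ to the point $(z_v,r_v)$ of the upper half-space model of $\mathbb H^{d+1}$. The distance $s$ between the images of $u$ and $v$ satisfies
$$\cosh s=1+\frac{|z_u-z_v|^2+(r_u-r_v)^2}{2r_ur_v}.$$
If $u\ne v$, then $|z_u-z_v|\ge r_u+r_v$, so $\cosh s\ge3$. If $uv$ is an edge, then $|r_u-r_v|\le|z_u-z_v|\le\theta\min(r_u,r_v)$, so $\cosh s\le1+\theta^2$.

Now apply the maps of Lemma 3. Adjacent vertices receive words at bounded distance. Vertices with the same words have images in a hyperbolic ball of radius $b^2$. These images are pairwise more than distance one apart, so their number is bounded. Lemma 7(a) gives the first claim. The second follows from Lemmas 2(a) and 7(c). ∎

### 4.2 Restoring a Boundary

The next lemma restores a deleted set $Z$ by blocking its neighbourhoods at all distances.

**Lemma 11.** *Let $G$ have maximum degree at most $\Delta$, and let $G-Z$ have an address system of complexity $c$. Suppose that $g:V(G)\to\mathbb Z_{\ge0}$ changes by at most one along each edge, and takes each value at most $c$ times on $Z$. Then $G$ has an address system whose complexity depends only on $c$ and $\Delta$.*

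*Proof.* By Lemma 7(c), we may assume that $G$ is connected and $Z\neq\emptyset$. Let $h(v)$ be the distance from $v$ to $Z$. Apply Section 3 to $G-Z$, with this height and $A=\lambda=1$. Every vertex outside $Z$ then has a home.

*Names.* Say that two regions of $\mathcal P_{k,j}$ *conflict* if one contains a vertex $u$ and the other a vertex $v$ with $h(u),h(v)<2k$ and $g(u)=g(v)$. Given $u$, any such $v$ is within distance $2k$ of some $z\in Z$ with $|g(z)-g(u)|\le2k$. There are thus at most $(4k+1)c(\Delta+1)^{2k}$ choices for $v$.

By Lemma 8(a), each region has fewer than $2^{bk}$ conflicts, for an integer $b$ depending only on $c$ and $\Delta$. Greedily give each region a binary *name* of length $bk$, so that conflicting regions have different names.

*Words.* For $v\notin Z$ and each pair $(k,j)$, form $c+1$ words. One is the name of the region of $v$, truncated to length $b\,e_{k,j}(v)$. The others are the local words of $v$, truncated to length $4c\,e_{k,j}(v)$. On $Z$, let all these words be empty.

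Each word changes by a bounded amount along every edge. Within $G-Z$ this is Lemma 9(d). For an edge leaving $Z$, it holds because exposure is at most one at height one.

Group the scales by the value of $\lg k$ modulo $3$. At each vertex, at most one scale in each group is active. We merge the corresponding words of a group into one map, which takes the word of the active scale, or is empty if there is none. The merged map also changes by a bounded amount along edges. Indeed, if the two ends use different scales, then each of the two words is empty at the other end, so both are short.

This leaves $3q(c+1)$ maps. We add three more: $g(v)$ in unary, $h(v)$ in unary, and a single letter giving the index $j$ of the home of $v$. The last is empty on $Z$.

*Distinct addresses.* Vertices with the same address agree on $g$ and $h$. If $h=0$, there are at most $c$ of them. Otherwise they have the same home $(k,j)$, so their names and local words for this pair are untruncated and equal. Their regions cannot conflict, and therefore coincide. By Lemma 8(a), they are the same vertex. Lemma 7(a) completes the proof. ∎

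In particular, taking $g=0$, we can restore any bounded number of vertices.

**Lemma 12.** *For fixed $a$ and $\Delta$, the subgraphs of $a$-almost-embeddable graphs that have maximum degree at most $\Delta$ have address systems of bounded complexity.*

*Proof.* First consider bounded-degree graphs of Euler genus at most $a$. In each component, take $Z$ from Lemma 4 and let $g$ be the distance from the root. Lemmas 10, 11 and 7(c) give an address system of bounded complexity.

In general, we may keep missing vertices as isolated vertices, and so assume that the graph itself is $a$-almost-embeddable. By Lemma 11, it suffices to treat $G_0\cup\dots\cup G_s$.

For $i\ge1$, assign each vertex $y$ of $G_i$ an index $j(y)$ with $y\in W_{j(y)}$, taking $j(x_j)=j$. Map $y$ to $x_{j(y)}$, and map the remaining vertices of $G_0$ to themselves. Each value is taken at most $a$ times. For each edge of $G_i$ whose ends have different images, draw the chord between these images in the disc of $G_i$. Draw the chords in general position, so that two cross once if their ends interleave, and do not cross otherwise.

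If $yz$ is an edge and $j(y)<j<j(z)$, then $y$ or $z$ belongs to $W_j$. Thus at most $a\Delta$ chords pass over any index $j$. A chord that crosses another passes over one of its ends, so each chord is crossed at most $2a\Delta$ times.

Replace the crossings by vertices. We obtain a graph of bounded degree and Euler genus at most $a$, in which the images of adjacent vertices are at distance at most $2a\Delta+1$. Apply Lemma 7(b). ∎

### 4.3 Excluded Minors

Let $G$ be a connected $K_t$-minor-free graph of maximum degree at most $\Delta$. Fix a tree-decomposition from Lemma 5, with tree $T$ and bags $B_\tau$. We cut $G$ into pieces that are attached to one another by a bounded number of edges.

**Lemma 13.** *Let $C\subseteq V(G)$, and let $\emptyset\ne S\subseteq C$ with $|S|\le2a\Delta$. There is a set $X$ with $S\subseteq X\subseteq C$ such that:*

*(a) each component $J$ of $G[C]-X$ has at most $2a$ neighbours in $X$; and*

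*(b) the graph $G_X$ has an address system of bounded complexity. Here $G_X$ is obtained from $G[X]$ by making $S$ a clique and, for each such $J$, making the neighbours of $J$ in $X$ a clique.*

*Proof.* For each vertex of $S$, choose a node whose bag contains it. Let $T_0$ be the smallest subtree containing these nodes. Let $M$ consist of the chosen nodes and the nodes of degree at least three in $T_0$, so that $|M|\le2|S|$. Each component of $T-M$ is joined to $M$ by one edge, or by two edges that both belong to $T_0$. Put
$$X=C\cap\bigcup_{\tau\in M}B_\tau .$$

The bags that meet a component $J$ of $G[C]-X$ all lie in one component $T_J$ of $T-M$. Every neighbour of $J$ in $X$ belongs to the adhesion set of an edge joining $T_J$ to $M$. This proves (a). Each vertex is adjacent to at most $\Delta$ components, so $G_X$ has bounded degree.

Let $Z\subseteq X$ consist of $S$ and the vertices of $C$ in the adhesion sets of those edges of $T_0$ that are incident with $M$. There are at most $2|M|$ such edges, so $|Z|$ is bounded. These adhesion sets separate the bags of $M$ from one another. Hence each vertex of $X\setminus Z$ lies in exactly one bag of $M$, and every edge of $G[X\setminus Z]$ stays within one such bag.

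Consider the clique added for a component $J$. If $T_J$ has two edges to $M$, the clique lies in $Z$. Otherwise it lies in a single adhesion set, which is a clique of a torso at a node of $M$. Thus $G_X-Z$ is a disjoint union of bounded-degree subgraphs of torsos. Lemmas 12, 7(c) and 11 give (b). ∎

We can now state the result of this section.

**Theorem 1.** *For fixed $t$ and $\Delta$, the $K_t$-minor-free graphs of maximum degree at most $\Delta$ have address systems of bounded complexity.*

*Proof.* By Lemma 7(c), assume that $G$ is connected. Apply Lemma 13 with $C=V(G)$ and with $S$ a single vertex, obtaining a *piece* $X$. Recurse on each component $J$ of $G[C]-X$. Its new set $S$ consists of its vertices with a neighbour in $X$. This set is nonempty and has size at most $2a\Delta$.

Throughout the recursion, every vertex of $C$ with a neighbour outside $C$ belongs to $S$. Consequently, the pieces form a rooted tree, and an edge of $G$ either lies within a piece or joins a piece to the set $S$ of one of its children.

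Give every $G_X$ an address system $f^X$ of a common complexity $c$. By Lemma 7(d), we may assume that one vertex of its set $S$ has only empty words. As $S$ is a clique of $G_X$, all words of vertices in $S$ have length at most $c$.

We define prefixes $\pi_i^X$, which are empty for the root piece. Let $X'$ be the child of $X$ arising from a component $J$. Choose an *anchor* $x\in X$ adjacent to $J$, and a number $r\le\Delta$ that distinguishes $J$ from the other components adjacent to $x$. Using new letters $\#_1,\dots,\#_\Delta$, put
$$\pi_i^{X'}=\pi_i^X\,f_i^X(x)\,\#_r .$$
The $i$th word of a vertex $v\in X$ is $\pi_i^Xf_i^X(v)$.

Along an edge inside a piece, each word changes by at most $c$. For an edge from $X$ to $X'$, the end in $X$ is equal or adjacent to the anchor in $G_X$, and the other end lies in the set $S$ of $X'$. Each word therefore changes by at most $2c+1$.

Finally, split the words of a vertex at the new letters. Starting from the root piece, the successive segments identify each anchor, and the new letter identifies the next piece. The last segments identify the vertex. Thus the addresses are distinct. ∎

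## 5 The Host Graph

Let $\mathcal G$ be a separable class of maximum degree at most $\Delta$, whose members have address systems of complexity $c$. The addresses may be far longer than $\lg N$, and we must compress them into $N$ positions.

We first distribute the vertices among the nodes of a balanced tree, so that few vertices lie at large heights. A vertex at height $h$ then has almost $h$ spare bits, which we use to distinguish it from the other vertices at its node. A final matching removes the unused positions.

### 5.1 Recursive Partition

**Lemma 14.** *Fix an integer $\lambda\ge1$. Let $U$ be a set of $m\ge2^\lambda$ vertices of a graph in $\mathcal G$, and let $Q\subseteq U$. Then $U$ can be split into $2^\lambda$ parts, each of size $\lfloor m/2^\lambda\rfloor$ or $\lceil m/2^\lambda\rceil$ and each containing at most $|Q|/2^\lambda+2$ vertices of $Q$, with $O(m^\alpha)$ edges between different parts.*

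*Proof.* Order $U$ by listing the two sides of a separator recursively, followed by the separator. Any gap in this order is crossed by at most $\sum_{i\ge0}\Delta\kappa(\beta^im)^\alpha=O(m^\alpha)$ edges.

Regard the order as cyclic, and consider the $m$ arcs of $\lfloor m/2\rfloor$ vertices. Their average number of vertices of $Q$ is some $\mu\in[(|Q|-1)/2,\,|Q|/2]$. This number changes by at most one between consecutive arcs, so some arc contains exactly $\lceil\mu\rceil$ vertices of $Q$. That arc and its complement each contain at most $|Q|/2+1$ vertices of $Q$. Every edge between them crosses one of two gaps.

Repeat in both halves with the inherited order, for $\lambda$ rounds in total. ∎

Given constants $\lambda$ and $h_0$ and an integer $N\ge2^{h_0}$, let $T_N$ be the complete $2^\lambda$-ary tree in which a node at depth $i$ has *height* $\lfloor\lg N\rfloor-i\lambda$, and whose leaves have height in $[h_0,h_0+\lambda)$. It has at most $N/2^h$ nodes of height $h$, and at least $N/2^{h_0+\lambda}$ leaves. Put $\epsilon=(1-\alpha)/4$.

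**Lemma 15.** *The constants $\lambda$ and $h_0$ can be chosen so that every $G\in\mathcal G$ with $N\ge2^{h_0}$ vertices has a partition into* buckets *$V_x$, $x\in T_N$, with the following properties.*

*(a) The ends of each edge lie in the buckets of equal or adjacent nodes.*

*(b) A node $x$ of height $h$ has $|V_x|\le2^{h+1}$. If $x$ is not a leaf, then $|V_x|\le2^{(1-3\epsilon)h}$.*

*(c) The bucket of every leaf is nonempty.*

*Proof.* Choose $\lambda$ with $(\Delta+1)2^{-\lambda}\le2^{-\alpha\lambda}/2$. We define sets $Q_x\subseteq U_x$ from the top down, starting with $U_x=V(G)$ and $Q_x=\emptyset$ at the root.

At an internal node $x$, take neighbourhoods in $G[U_x]$. Use Lemma 14 to split $U_x$ into the sets $U_y$ of the children of $x$, balancing the set $\Gamma[Q_x]$. Let $S_x$ be the set of ends of the edges cut, and put
$$Y_x=Q_x\cup S_x,\qquad Q_y=\Gamma[Y_x]\cap U_y .$$
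At a leaf, put $Y_x=U_x$. Place each vertex in the bucket of the highest node $x$ for which it belongs to $Y_x$.

At height $h$ we have $2^h\le|U_x|\le2^{h+1}$, and hence $|S_x|\le C_12^{\alpha h}$ for a constant $C_1$. For each child $y$,
$$|Q_y|\le(\Delta+1)2^{-\lambda}|Q_x|+2+(\Delta+1)C_12^{\alpha h}.$$
By induction, $|Q_x|\le C_22^{\alpha h}$, where $C_2=2^{\alpha\lambda+1}(2+(\Delta+1)C_1)$. Choose $h_0\ge1$ so that $C_1+C_2\le2^{\epsilon h_0}$. Since $\alpha+\epsilon=1-3\epsilon$, this proves (b).

At a leaf $y$, every vertex of $U_y$ that was placed higher belongs to $Q_y$, and $|Q_y|<2^h\le|U_y|$. This proves (c).

For (a), let $uv$ be an edge, with $u\in V_x$ placed at least as high as $v$. If $v\notin U_x$, the edge was cut at a proper ancestor of $x$, and $u$ would have been placed there or higher. So $v\in U_x$. Either $v\in Y_x$, or $v\in Q_y\subseteq Y_y$ for a child $y$ of $x$. ∎

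### 5.2 Graph Labelling

Put $q=2^c$ and $L(h)=\lfloor(1-2\epsilon)h\rfloor$. Fix an integer
$$A\ge\max\{\,2(h_0+\lambda),\ 48qc^2\lg(c+1)/\epsilon\,\}. \tag{2}$$
Active scales are defined as in Section 3, using this $A$. A *state* consists of:

1. a node $x$ of $T_N$, whose height we denote by $h$;
2. a *tape* of $L(h)$ bits; and
3. for each scale $k$ active at height $h$ and each $j\le q$, a *head position* $p_{k,j}\in\{0,\dots,L(h)\}$ and $c$ words over $\{1,\dots,c\}$ of length at most $4ck$.

For inactive scales, we regard the head positions as zero and the words as empty. Tape positions are numbered from one, and bits beyond the end of the tape are regarded as zero.

Put $\Lambda=c+8\lambda c+4\lambda A$. Two distinct states are *adjacent* if:

- their nodes are equal or adjacent;
- corresponding head positions differ by at most $\Lambda$, and corresponding words are at distance at most $\Lambda$; and
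- their tapes differ only at positions swept by a head, that is, at positions $r$ with $\min(p_{k,j},p'_{k,j})<r\le\max(p_{k,j},p'_{k,j})$ for some $(k,j)$.

This graph of states depends on $N$ and on the constants, but not on $G$.

**Lemma 16.** *The graph of states has $O(N)$ vertices and bounded degree.*

*Proof.* At height $h$, at most three scales are active, and each is less than $2h/A$. By (2), the number of states at a node of height $h$ is at most
$$2^{(1-2\epsilon)h}\,(h+1)^{3q}\,(c+1)^{24qc^2h/A}\le2^{(1-3\epsilon/2)h}(h+1)^{3q}=O(2^{(1-\epsilon)h}).$$
The total is $O(N\sum_h2^{-\epsilon h})=O(N)$.

Given a state, there are at most $2^\lambda+2$ choices for the node of a neighbour. At most six scales are active at one of the two nodes, and each of their heads and words has a bounded number of choices. Once the heads are chosen, at most $6q\Lambda$ tape bits may change. ∎

### 5.3 Navigation

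Let $G\in\mathcal G$ have $N\geq 2^{h_0}$ vertices. Take the buckets of Lemma 15, and let $h(v)$ be the height of the node whose bucket contains $v$. This function changes by at most $\lambda$ along an edge, so Section 3 applies.

Give each region of each partition $\mathcal P_{k,j}$ a binary *name* of length $2Ak$. We choose the names in Lemma 18. The state $\sigma(v)$ of a vertex $v\in V_x$ is as follows.

- Its node is $x$.
- Its head positions are $p_{k,j}(v)=\min\{L(h(v)),\,2A\,e_{k,j}(v)\}$.
- Its words are the local words $w_{k,j,i}(v)$, truncated to length $4c\,e_{k,j}(v)$.
- For each $(k,j)$, take the first $p_{k,j}(v)$ bits of the name of the region containing $v$, and pad them with zeros. The tape is the bitwise exclusive-or of these strings.

A single name may fill the entire tape, so there is no room to store the names side by side. Superimposing them lets each head write or erase its own name independently of the others.

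**Lemma 17.** *For any choice of names, adjacent vertices have equal or adjacent states.*

*Proof.* Let $uv$ be an edge. Its nodes are equal or adjacent by Lemma 15(a). By Lemma 9, head positions change by at most $4\lambda A$, and words by at most $c+8\lambda c$.

Fix $(k,j)$. If $u$ and $v$ lie in different regions, this pair contributes zero to both tapes. Otherwise it contributes two prefixes of the same name, which differ only at positions swept by its head. ∎

**Lemma 18.** *The names can be chosen so that each state is assigned to a bounded number of vertices.*

*Proof.* Buckets of height less than $A$ have bounded size. Consider a node $x$ of height $h\ge A$. By (2), it is not a leaf. Let $k$ be the scale with $Ak\le h<2Ak$, and let $K=\lceil66/\epsilon\rceil$.

Choose all names independently and uniformly at random. Let $E_{x,j}$ be the event that some $K$ vertices of $V_x$ with home $(k,j)$ have the same state.

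*Probability.* Fix $K$ vertices of $V_x$ with this home. Their local words for $(k,j)$ are untruncated. If two of them lie in one region of $\mathcal P_{k,j}$, their states differ by Lemma 8(a).

Otherwise they lie in $K$ different regions, and $p_{k,j}=L(h)$ at each of them. Condition on the names of all other regions, including those of all other partitions. The $K$ tapes are then independent and uniform, so they agree with probability $2^{-(K-1)L(h)}$. Using Lemma 15(b) and $\epsilon h\ge2$,
$$\Pr(E_{x,j})\le2^{(1-3\epsilon)hK-(K-1)L(h)}\le2^{h-K(\epsilon h-1)}\le2^{-32h}.$$

*Dependence.* The event $E_{x,j}$ is determined by the names of the regions that meet $V_x$ and whose scales are active at height $h$. There are at most $3q2^h$ such regions. Each has scale less than $2h/A$, and so has at most $2^h$ vertices by Lemma 8(a) and (2). A vertex lies in one bucket, and a bucket has $q$ events. Thus at most $3q^22^{2h}$ events share a name with $E_{x,j}$.

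If such an event belongs to a node of height $h'$, some scale $k'$ is active at both heights. Hence $h'>Ak'/2>h/8$, and the event has probability at most $2^{-4h}$. These probabilities sum to at most $3q^22^{-2h}\le1/4$, since $h\ge A\ge48q$.

By Lemma 6, some choice of names avoids all the events. Each state of height at least $A$ is then assigned to fewer than $qK$ vertices. ∎

### 5.4 Removing Unused Positions

The preceding lemmas give a host with $O(N)$ vertices. To reach exactly $N$, we use the fact that some positions are occupied for every $G$.

**Lemma 19.** *Fix an integer $C\ge1$. Let $R\subseteq\mathcal S$ be sets with $|R|\ge N/C$ and $|\mathcal S|\le CN$. There is a bipartite graph between $\mathcal S$ and $\{1,\dots,N\}$, with degree bounded in terms of $C$, in which every $N$-element set $I$ with $R\subseteq I\subseteq\mathcal S$ has a perfect matching to $\{1,\dots,N\}$.*

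*Proof.* There is an absolute constant $\eta>0$ such that, for every $N$, some bounded-degree graph on $\{1,\dots,N\}$ has $|\Gamma[Y]|\ge(1+\eta)|Y|$ whenever $|Y|\le N/2$ [18]. Choose $s$ with $(1+\eta)^s\ge2C$, and join all pairs at distance at most $2s$. In the resulting graph, every set $Y$ satisfies
$$|\Gamma[Y]|\ge\min\{2C|Y|,\ N-N/(2C)\}. \tag{3}$$
Indeed, suppose that more than $N/(2C)$ vertices lie outside $\Gamma[Y]$. In the original graph, their $s$-neighbourhood has more than $N/2$ vertices and avoids the $s$-neighbourhood of $Y$. The latter therefore has fewer than $N/2$ vertices, and so has at least $2C|Y|$.

Choose maps $\phi:\mathcal S\to\{1,\dots,N\}$ and $\psi:\{1,\dots,N\}\to R$, each taking every value at most $C$ times. Join $z\in\mathcal S$ to $y$ if $y\in\Gamma[\phi(z)]$ or $z\in\psi(\Gamma[y])$. The degrees are bounded, and (3) gives two facts.

- A set $X\subseteq\mathcal S$ has at least $\min\{|X|,N-N/(2C)\}$ neighbours.
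- A set $Y\subseteq\{1,\dots,N\}$ with $|Y|\le N/(2C)$ has at least $|Y|$ neighbours in $R$.

Suppose that $X\subseteq I$ has fewer than $|X|$ neighbours. By the first fact, its set $Y$ of non-neighbours in $\{1,\dots,N\}$ has size at most $N/(2C)$. By the second, $Y$ has at least $|Y|$ neighbours in $R\subseteq I$, and none of them is in $X$. Hence $|X|\le N-|Y|$, a contradiction. Hall's theorem gives the matching. ∎

Lemmas 15–19 lead to the following theorem.

**Theorem 2.** *Let $\mathcal G$ be a separable class of bounded degree whose members have address systems of bounded complexity. There is a constant $D$ such that, for every $N$, some graph $H_N$ with $N$ vertices and maximum degree at most $D$ contains every $N$-vertex member of $\mathcal G$ as a spanning subgraph.*

*Proof.* For $N<2^{h_0}$, take a complete graph. Otherwise, let $C_0$ be the bound from Lemma 18, and replace each state by $C_0$ numbered *slots*. Join two slots if their states are equal or adjacent. By Lemma 16, the set $\mathcal S$ of slots has size $O(N)$, and this graph has bounded degree.

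Given $G$, put the vertices that share a state into its slots, starting with the first. By Lemma 17, this embeds $G$ in the graph of slots.

No scale is active at a leaf of $T_N$, by (2). Every vertex in a leaf bucket therefore has the state consisting of that leaf and an all-zero tape. Let $R$ contain the first slot of each such state. Then $|R|=\Omega(N)$, the set $R$ does not depend on $G$, and all its slots are occupied by Lemma 15(c).

Take the bipartite graph of Lemma 19. Define $H_N$ on $\{1,\dots,N\}$ by joining distinct $y$ and $y'$ whenever they are joined, respectively, to two adjacent slots. This graph has bounded degree and does not depend on $G$. Match the $N$ occupied slots to $\{1,\dots,N\}$. The resulting bijection sends every edge of $G$ to an edge of $H_N$. ∎

## 6 Applications

Combining Theorem 2 with Lemmas 1, 2 and 10 and Theorem 1 gives our main result.

**Theorem 3.** *Let $\mathcal G$ be one of the following classes:*

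1. *the planar graphs of maximum degree at most $\Delta$;*
2. *the $K_t$-minor-free graphs of maximum degree at most $\Delta$, for fixed $t$; or*
3. *the dual graphs of well-shaped meshes in $\mathbb R^d$, for fixed $d\ge2$ and fixed aspect ratio.*

*There is a constant $D$ such that, for every $N$, a single graph with $N$ vertices and maximum degree at most $D$ contains every $N$-vertex member of $\mathcal G$ as a spanning subgraph.*

### 6.1 Induced-Universal Graphs

The following conversion is in the spirit of Chung [11].

**Corollary 1.** *For each class in Theorem 3, there is a graph with $O(N)$ vertices and bounded degree that contains every $N$-vertex member as an induced subgraph.*

*Proof.* Take all pairs $(y,F)$, where $y\in V(H_N)$ and $F$ is a set of edges of $H_N$ incident with $y$. Join $(y,F)$ to $(y',F')$ if $yy'\in F\cap F'$. There are at most $2^DN$ vertices, each of degree at most $D2^D$. Given a copy of $G$ in $H_N$, choose for each $y$ the set of incident edges that the copy uses. These pairs induce $G$. ∎

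### 6.2 Path Traversal in the Bit-Probe Model

In the bit-probe model, a query is charged only for the stored bits that it reads. As usual for succinct representations, the encoder chooses the numbering of the vertices. Jacobson's $O(N)$-bit representation of planar graphs uses $O(\lg N)$ probes for an adjacency query [19]. For bounded degree, one probe suffices.

**Corollary 2.** *Every $N$-vertex graph in a class from Theorem 3 can be stored in $O(N)$ bits, with vertices numbered $1,\dots,N$, so that adjacency is tested with at most one probe and the neighbours of a vertex are listed with $O(1)$ non-adaptive probes. A path of length $\ell$ can thus be traversed with $O(\ell)$ probes.*

*Proof.* The graph $H_N$ is fixed and is part of the query algorithm. Store one bit for each of its edges, indicating whether the copy of $G$ uses that edge. ∎

## 7 Conclusions and Open Problems

We have shown that the theorem of Bhatt, Chung, Leighton and Rosenberg for trees extends to planar graphs, to all proper minor-closed classes, and to well-shaped meshes. The host has the smallest possible number of vertices, and its degree is independent of $N$.

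Several questions remain. Theorem 2 requires both separators and an address system, and we do not know whether separators alone suffice. Our degree bound is very large, and it would be interesting to determine its true dependence on $\Delta$, even for planar graphs. Finally, Corollary 2 counts probes only. We have not shown that the neighbours of a vertex of $H_N$ can be computed in constant time on a word RAM without storing the host.

## References

[1] D. Adjiashvili and N. Rotbart. Labeling schemes for bounded degree graphs. *ICALP*, 2014.

[2] P. K. Agarwal, L. Arge, T. M. Murali, K. R. Varadarajan and J. S. Vitter. I/O-efficient algorithms for contour-line extraction and planar graph blocking. *SODA*, 1998.

[3] N. Alon, M. Capalbo, Y. Kohayakawa, V. Rödl, A. Ruciński and E. Szemerédi. Universality and tolerance. *FOCS*, 2000.

[4] N. Alon, P. Seymour and R. Thomas. A separator theorem for nonplanar graphs. *J. Amer. Math. Soc.* 3, 1990.

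[5] N. Alon and J. H. Spencer. *The Probabilistic Method*. Wiley, 4th edition, 2016.

[6] I. Benjamini, O. Schramm and Á. Timár. On the separation profile of infinite graphs. *Groups Geom. Dyn.* 6, 2012.

[7] S. N. Bhatt, F. R. K. Chung, F. T. Leighton and A. L. Rosenberg. Universal graphs for bounded-degree trees and planar graphs. *SIAM J. Discrete Math.* 2, 1989.

[8] S. Buyalo, A. Dranishnikov and V. Schroeder. Embedding of hyperbolic groups into products of binary trees. *Invent. Math.* 169, 2007.

[9] M. Capalbo. Small universal graphs for bounded-degree planar graphs. *Combinatorica* 22, 2002.

[10] M. Capalbo and S. R. Kosaraju. Small universal graphs. *STOC*, 1999.

[11] F. R. K. Chung. Universal graphs and induced-universal graphs. *J. Graph Theory* 14, 1990.

[12] F. R. K. Chung and R. L. Graham. On universal graphs for spanning trees. *J. London Math. Soc.* 27, 1983.

[13] C. Dillabaugh. *External Memory Algorithms for Path Traversal in Graphs*. PhD thesis, Carleton University, 2013. arXiv:1308.4469.

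[14] G. Ding and B. Oporowski. Some results on tree decomposition of graphs. *J. Graph Theory* 20, 1995.

[15] V. Dujmović, C. Gavoille, G. Joret, P. Micek, P. Morin and D. R. Wood. You can have it all: Small sparse induced-universal graphs for minor-closed classes. arXiv:2611.14194, 2026.

[16] V. Dujmović, G. Joret, P. Micek, P. Morin, T. Ueckerdt and D. R. Wood. Planar graphs have bounded queue-number. *J. ACM* 67, 2020.

[17] L. Esperet, G. Joret and P. Morin. Sparse universal graphs for planarity. *J. London Math. Soc.* 108, 2023.

[18] S. Hoory, N. Linial and A. Wigderson. Expander graphs and their applications. *Bull. Amer. Math. Soc.* 43, 2006.

[19] G. Jacobson. Space-efficient static trees and graphs. *FOCS*, 1989.

[20] G. Kant and H. L. Bodlaender. Triangulating planar graphs while minimizing the maximum degree. *Inform. and Comput.* 135, 1997.

[21] P. Koebe. Kontaktprobleme der konformen Abbildung. *Ber. Sächs. Akad. Wiss. Leipzig* 88, 1936.

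[22] G. L. Miller, S.-H. Teng, W. Thurston and S. A. Vavasis. Geometric separators for finite-element meshes. *SIAM J. Sci. Comput.* 19, 1998.

[23] R. Montgomery. Spanning trees in random graphs. *Adv. Math.* 356, 2019.

[24] N. Robertson and P. D. Seymour. Graph minors. XVI. Excluding a non-planar graph. *J. Combin. Theory Ser. B* 89, 2003.

[25] B. Rodin and D. Sullivan. The convergence of circle packings to the Riemann mapping. *J. Differential Geom.* 26, 1987.
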